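\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\reach}{\rightsquigarrow}
\DeclareMathOperator{\fin}{fin}
\DeclareMathOperator{\dist}{dist}
\let\le\leqslant
\let\ge\geqslant

\begin{document}

\title{Optimal reachability labels for planar digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the vertices of every $n$-vertex planar digraph can be given labels of $O(\log n)$ bits so that the labels of $u$ and $v$ alone determine whether there is a directed path from $u$ to $v$. This is optimal up to a constant factor, and settles a problem left open by Blake, Micek, and Trotter. The shortest labels known so far, due to Thorup, have $O(\log^2 n)$ bits. The result extends to every fixed surface. It also gives a digraph of polynomial size that contains an induced copy of the transitive closure of every $n$-vertex planar digraph.
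\end{abstract}

\maketitle

\section{Introduction}

For vertices $u,v$ of a digraph, write $u\reach v$, and say that $u$ \emph{reaches} $v$, if there is a directed path (a \emph{dipath}, possibly of length $0$) from $u$ to $v$. A class of digraphs has an \emph{$f(n)$-bit reachability labelling scheme} if there is a single function $R$, the \emph{decoder}, with the following property. The vertices of each $n$-vertex digraph in the class can be given bitstrings $\ell(v)$ of length at most $f(n)$ so that $R(\ell(u),\ell(v))=1$ exactly when $u\reach v$. How long must such labels be for planar digraphs?

The vertices of a dipath need distinct labels, so $\Omega(\log n)$ bits are necessary. For general digraphs the answer is $n/4+o(n)$~\cite{BEGS}. For planar digraphs, Thorup~\cite{Thorup} obtained $O(\log^2 n)$ bits in 2001, and we know of no later improvement. Holm, Rotenberg, and Thorup~\cite{HRT} found a data structure with $O(n\log n)$ bits in total that answers planar reachability queries in constant time, but it is not a labelling scheme.

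Labels of $O(\log n)$ bits are known in special cases. Kameda~\cite{Kameda} treated acyclic plane digraphs with one source and one sink, both on the outer face. Blake, Micek, and Trotter~\cite{BMT} treated all acyclic planar digraphs with one source, and stated the general case as an open problem. We solve this problem.

\begin{theorem}\label{thm:planar}
Planar digraphs have an $O(\log n)$-bit reachability labelling scheme.
\end{theorem}

A standard cutting argument then carries the result to other surfaces.

\begin{theorem}\label{thm:genus}
Digraphs of Euler genus at most $g$ have an $O((g+1)\log n)$-bit reachability labelling scheme.
\end{theorem}

Ne\v{s}et\v{r}il and Pudl\'ak~\cite{NP} asked in 1989 whether planar posets have bounded Boolean dimension. A constant bound for posets with planar cover graphs would imply Theorem~\ref{thm:planar}, and this is the route taken in~\cite{BMT} for one source. We use the one-source result as a black box, but we do not answer that question.

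\medskip
\noindent\textbf{Induced-universal graphs.}
Append a vertex number to each label, take all bitstrings up to the resulting length as vertices, and let the decoder define the edges~\cite{KNR}. This gives the following, where Thorup's scheme gives $n^{O(\log n)}$ vertices.

\begin{corollary}
For every $n$ there is a digraph with $n^{O(1)}$ vertices that contains the transitive closure of every $n$-vertex planar digraph as an induced subdigraph.
\end{corollary}

Our main tool adapts an idea from the construction of sparse universal graphs by Esperet, Joret, and Morin~\cite{EJM}, which builds on the adjacency labels of Dujmovi\'c et al.~\cite{DEGJMM}. There, a vertex has positions in several binary search trees. The trees are built together, and their weights are chosen so that the bits spent in one tree are saved in another. All the positions of a vertex then cost hardly more than one.

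In Thorup's scheme a vertex stores a position of $O(\log n)$ bits at each of $O(\log n)$ levels of a recursive decomposition. We also store positions at $O(\log n)$ levels, in a different decomposition, with one search tree for each piece. The tree of a piece is biased towards positions suggested by the pieces below it. Planarity implies that each piece correctly predicts the positions of its vertices at all but a constant number of higher levels, and this makes the total cost telescope. We need neither the product structure theorem nor the rebalancing operations used in~\cite{DEGJMM,EJM}.

Several other ingredients have earlier sources. Passing keys between trees with geometrically decreasing weight is a form of fractional cascading~\cite{CG}. Telescoping code lengths appear in many labelling schemes, for instance~\cite{AGKR,DGJMMW}. The reduction to two layers is Thorup's~\cite{Thorup}. Separators that are closed under reachability are central to~\cite{HRT}, and uncrossing dipaths in a disk goes back at least to~\cite{Subramanian}.

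\medskip
\noindent\textbf{Paper organization.}
Section~\ref{sec:prel} collects our tools, including the lemma on search trees. Section~\ref{sec:reduction} reduces Theorems~\ref{thm:planar} and~\ref{thm:genus} to a statement about digraphs drawn in a disk, and Section~\ref{sec:disk} proves that statement.

\section{Preliminaries}\label{sec:prel}

\subsection{Digraphs and labels}

Logarithms are binary and $[N]:=\{1,\dots,N\}$. Loops and repeated edges do not affect reachability and are always discarded. Connectivity, planarity and genus refer to the underlying undirected graph. A list of $k$ bitstrings of total length $L$ can be encoded in $O(k+L)$ bits, so we describe labels as lists. Whenever we say that something can be decided from two labels, the decoder does not depend on the instance.

\begin{theorem}[Blake, Micek, and Trotter~\cite{BMT}]\label{thm:source}
Acyclic planar digraphs with exactly one source have an $O(\log n)$-bit reachability labelling scheme.
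\end{theorem}

\subsection{Binary search trees}

The \emph{signature} of a node $x$ in a binary search tree $T$ is the bitstring that records the left and right turns from the root to $x$. Its length is the depth $d_T(x)$. Two nodes of the same tree can be compared from their signatures alone.

\begin{lemma}[folklore, see Lemma 5 in~\cite{DEGJMM}]\label{lem:biased}
For every $w:[N]\to\mathbb{R}_{>0}$ with total weight $W$, there is a binary search tree $T$ on $[N]$ with $d_T(x)\le\log(W/w(x))$ for all $x$.
\end{lemma}

A \emph{hierarchy} on $[N]$ is a rooted tree whose nodes, called \emph{pieces}, are non-empty subsets of $[N]$. The root is $[N]$, and the children of a piece $X$ are pairwise disjoint subsets of $X$, each of size at most $|X|/2$. We write $X\prec Y$ if $X$ is a strict ancestor of $Y$, and $\dist(X,Y)$ for their distance in the tree. A \emph{branch} is a path from the root to some piece. It has at most $\log N+1$ pieces.

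A \emph{key system} consists of a set of \emph{objects}, a branch $P(o)$ for each object $o$, and a set of \emph{keys} $K_X(o)\subseteq[N]$ for each $X\in P(o)$. For an integer $\beta\ge1$, the system is \emph{$\beta$-predictable} if each $K_X(o)$ has size at most $\beta$ and there are sets $K(X,Y)\subseteq[N]$, one for each pair $X\prec Y$, such that
\begin{itemize}
\item[(K1)] $|K(X,Y)|\le\beta\dist(X,Y)$;
\item[(K2)] for every object $o$ and every $Y\in P(o)$, we have $K_X(o)\subseteq K(X,Y)$ for all but at most $\beta$ pieces $X\prec Y$.
\end{itemize}

\begin{lemma}\label{lem:trees}
For every $\beta$-predictable key system with $N\ge2$, there are binary search trees $T_X$ on $[N]$, one for each piece $X$, such that every object $o$ satisfies
\[
\sum_{X\in P(o)}\ \sum_{x\in K_X(o)} d_{T_X}(x)=O(\beta^2\log N).
\]
\end{lemma}

\begin{proof}
Obtain $T_X$ from Lemma~\ref{lem:biased} with the weights
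\[
w_X(x):=\frac1N+\sum_{Y\succ X\,:\,x\in K(X,Y)}\left(\frac{|Y|}{|X|}\right)^2 .
\]
The descendants $Y$ of $X$ at distance $k$ are disjoint and have size at most $2^{-k}|X|$, so the sum of $(|Y|/|X|)^2$ over them is at most $2^{-k}$. By (K1), the total weight is at most $1+\sum_{k\ge1}\beta k2^{-k}\le3\beta$. Hence
\begin{align}
d_{T_X}(x)&\le\log(3\beta)+\log N &&\text{for all }x\in[N],\label{eq:any}\\
d_{T_X}(x)&\le\log(3\beta)+2\log(|X|/|Y|) &&\text{for all }x\in K(X,Y).\label{eq:predicted}
\end{align}

Let $P(o)=X_0,\dots,X_h$. Call an index $i$ \emph{predicted} if $K_{X_i}(o)\subseteq K(X_i,X_j)$ for some $j$ with $i<j\le h$, and let $j(i)$ be the least such $j$. By (K2) with $Y=X_h$, at most $\beta+1$ indices are not predicted.

Fix $m\in[h]$. If $i$ is predicted and $i<m\le j(i)$, then either $i=m-1$, or $X_i$ is one of the exceptions in (K2) for $Y=X_{m-1}$. So there are at most $\beta+1$ such $i$, and
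\[
\sum_{i\text{ predicted}}\log\frac{|X_i|}{|X_{j(i)}|}
=\sum_{i\text{ predicted}}\ \sum_{m=i+1}^{j(i)}\log\frac{|X_{m-1}|}{|X_m|}
\le(\beta+1)\log N .
\]
Use \eqref{eq:predicted} for the predicted indices and \eqref{eq:any} for the others. The sum in the statement is then at most $\beta\bigl((h+1)\log(3\beta)+3(\beta+1)\log N\bigr)$, and $h\le\log N$.
\end{proof}

\subsection{Tree-decompositions}

A \emph{tree-decomposition} of a graph assigns a set of vertices, called a \emph{bag}, to each node of a tree. Each edge must lie in a bag, and the nodes whose bags contain a given vertex must form a non-empty subtree. It follows that the nodes whose bags meet a given connected subgraph also form a subtree. A \emph{root path} of a rooted tree is a path that starts at the root. We use three standard facts.

\begin{lemma}[\cite{RS}]\label{lem:balanced}
For every tree-decomposition of a graph $\Gamma$ and every $X\subseteq V(\Gamma)$, there is a bag $S$ such that each component of $\Gamma-S$ has at most $|X|/2$ vertices in $X$.
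\end{lemma}

\begin{lemma}[see \cite{Eppstein99}]\label{lem:cotree}
Let $\Delta$ be a plane triangulation with a rooted spanning tree. For each face $f$, let $B_f$ consist of the vertices of the root paths to the three corners of $f$. Then the sets $B_f$ are the bags of a tree-decomposition of $\Delta$.
\end{lemma}

\begin{lemma}[see \cite{Eppstein03}]\label{lem:cut}
Let $G$ be a connected graph of Euler genus at most $g$ with a rooted spanning tree. Then $G$ can be made planar by deleting the vertices of at most $2g$ root paths.
\end{lemma}

In Lemma~\ref{lem:cotree} the indexing tree consists of the duals of the non-tree edges. In Lemma~\ref{lem:cut} the paths lead to the ends of the at most $g$ edges left over by a tree--cotree decomposition.

\section{Reduction to a disk}\label{sec:reduction}

A \emph{disk instance} is a pair $(D,\rho)$ of the following kind. The digraph $D$ is acyclic and is drawn without crossings in a closed disk. The drawing meets the boundary in exactly $N\ge3$ points. These are sinks of $D$, called \emph{terminals}, and are named $1,\dots,N$ in cyclic order. The other vertices are \emph{inner}. The function $\rho:[N]\to[N]$ satisfies $\rho(p)\ge p$, and the intervals $J(p):=\{p,\dots,\rho(p)\}$ satisfy
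\begin{equation}\label{eq:nested}
q\in J(p)\quad\Longrightarrow\quad J(q)\subseteq J(p).
\end{equation}
Thus any two of these intervals are nested or disjoint. Let $A(u)$ be the set of terminals that $u$ reaches. An inner vertex $u$ \emph{covers} a terminal $z$ if $z\in J(p)$ for some $p\in A(u)$.

\begin{theorem}\label{thm:disk}
The vertices of every disk instance with $N$ terminals can be given labels of $O(\log N)$ bits so that the labels of an inner vertex $u$ and a terminal $z$ decide whether $u$ covers $z$.
\end{theorem}

In this section we assume Theorem~\ref{thm:disk} and deduce Theorems~\ref{thm:planar} and~\ref{thm:genus}.

\subsection{Two depth-first searches}

\begin{lemma}\label{lem:twolayers}
Let $G$ be an acyclic planar digraph with at most $n$ vertices, let $s$ be a source of $G$, and let $H$ be the subdigraph induced by the vertices that $s$ reaches. The vertices of $G$ can be given labels of $O(\log n)$ bits that decide whether $u\reach v$, for all $u\in V(G)$ and $v\in V(H)$.
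\end{lemma}

\begin{proof}
No edge leaves $H$, and $s$ is the only source of $H$. Theorem~\ref{thm:source} gives each vertex of $H$ an \emph{$H$-label}, and these labels settle the case $u\in V(H)$. We may assume that some edge enters $H$. Fix an embedding of $G$ in the sphere.

The \emph{clockwise search} is the following depth-first search from $s$. On arriving at a vertex $w$ along an edge, it scans all other edges of $G$ at $w$ in clockwise order, starting just after that edge. (At $s$ it scans all edges, starting anywhere.) If the scanned edge leads from $w$ to an unvisited vertex, then it becomes a \emph{tree edge} and the search continues recursively from that vertex. Otherwise the scan is recorded as an \emph{event at $w$}. When all the edges have been handled, one last event $\fin(w)$ is recorded at $w$. The \emph{counterclockwise search} is defined symmetrically. The definitions in the next three paragraphs are made for each search separately.

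The tree edges form a spanning tree $T$ of $H$, directed away from $s$. Number the events $1,\dots,N$ in order of time, so that $3\le N=O(n)$. The events at $w$ and at its descendants in $T$ form an interval $I(w)$ that ends with $\fin(w)$. An edge that enters $H$ from outside yields one event. An edge $xy$ of $H$ that is not in $T$ is a \emph{chord}, and yields a \emph{tail event} at $x$ and a \emph{head event} at $y$. At the time of the tail event, $y$ has been visited, and $y$ is not an ancestor of $x$ because $G$ is acyclic. Therefore
\begin{equation}\label{eq:backward}
\text{the tail event of a chord $xy$ comes after all of $I(y)$.}
\end{equation}
The \emph{span} of a chord is the set of events strictly between its head event and its tail event.

Removing a thin open neighbourhood of $T$ from the sphere leaves a closed disk. The ends of non-tree edges at vertices of $H$ meet its boundary in the order of their events, and we insert a boundary point for each event $\fin(w)$ at its place in this order. Chords are disjoint curves in the disk, so their spans are nested or disjoint. After deleting the chords we are left with a digraph $D$ whose inner vertices are those of $G-V(H)$ and whose terminals are the events. Set $\rho(p):=\fin(w)$ for each event $p$ at $w$. Then $J(p)\subseteq I(w)$, so \eqref{eq:nested} holds and $(D,\rho)$ is a disk instance.

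Let $u\notin V(H)$. No dipath of $D$ crosses a chord, so a span that meets $A(u)$ contains $A(u)$. If some span meets $A(u)$, let $x^*y^*$ be the chord with the smallest such span, and call the paths of $T$ from $s$ to $x^*$ and to $y^*$ \emph{guard paths} of $u$.

Over both searches, $u$ has at most four guard paths, and they are dipaths of $H$. On each of them, the first vertex that $u$ reaches in $G$, if there is one, is a \emph{guard} of $u$.

\begin{claim}\label{cl:guards}
Let $u\notin V(H)$ and $v\in V(H)$. Then $u\reach v$ if and only if some guard of $u$ reaches $v$, or $u$ covers $\fin(v)$ in one of the two disk instances.
\end{claim}

\begin{proof}[Proof of the claim]
If a guard of $u$ reaches $v$, then so does $u$. Suppose that $\fin(v)\in J(p)$, where $p\in A(u)$ is an event at $c$. Then $u\reach c$, and $v$ is a descendant of $c$ because $\fin(v)\in I(c)$. So $u\reach v$.

Conversely, consider a dipath from $u$ to $v$. It enters $H$ along an edge $e$ with head $c\ne s$, and continues as a dipath $Q$ of $H$ from $c$ to $v$. If $Q$ meets a guard path, then the guard on that path reaches $v$. So assume that $Q$ avoids all guard paths. In either search, let $p\in A(u)$ be the event of $e$. If $v=c$ then $\fin(v)\in J(p)$, so assume that $Q$ has a first edge $q$. We first establish two facts that hold in both searches.

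\smallskip
(a) \emph{No chord on $Q$ has $p$ in its span.} We may assume that $x^*y^*$ exists. Let $\Sigma$ be its span. For $w\in V(Q)$, the interval $I(w)$ contains neither event of $x^*y^*$, since $w$ is not on a guard path. Hence $I(w)\subseteq\Sigma$ as soon as $I(w)$ meets $\Sigma$. This applies to $c$, because $p\in\Sigma$. It passes from each vertex of $Q$ to the next: along a tree edge the interval shrinks, and a chord with its tail event in $\Sigma$ has its head event in $\Sigma$. So every chord on $Q$ has a span strictly smaller than $\Sigma$, and (a) follows from the choice of $x^*y^*$.

\smallskip
(b) \emph{No chord with head $c$ has its head event before $p$.} By \eqref{eq:backward}, such a chord would have $p$ in its span. The head event of $x^*y^*$ would then lie weakly between that head event and $p$, and hence in $I(c)$. This would put $c$ on a guard path.

\smallskip
Next we show that one of the searches scans $e$ before $q$ at $c$. Let $e_1$ and $e_2$ be the tree edges entering $c$ in the clockwise and the counterclockwise search, respectively. Suppose that the clockwise search scans $q$ before $e$. Either $e_2=e_1$, or $e_2$ is a chord of the clockwise search and is scanned after $e$ at $c$, by (b). In both cases, turning clockwise from $e_1$ we meet $q$, then $e$, then $e_2$. Turning counterclockwise from $e_2$ we therefore meet $e$ before $q$.

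Work in a search that scans $e$ before $q$. We show by induction along $Q$ that $I(w)\subseteq J(p)\setminus\{p\}$ for every $w\in V(Q)\setminus\{c\}$. Let $w'w$ be the edge of $Q$ entering $w$. It is scanned at $w'$ after $p$ and before $\fin(c)$, by the choice of the search if $w'=c$ and by induction otherwise. If it is a tree edge, we are done. If it is a chord, then its head event precedes its tail event by \eqref{eq:backward}, and follows $p$ by (a). So $w$ is a descendant of $c$, and $w\neq c$. Thus $I(w)$ is a subinterval of $I(c)$ that avoids $p$ and contains an event after $p$, as required. Taking $w=v$ gives $\fin(v)\in J(p)$.
\end{proof}

A vertex $v\in V(H)$ stores its $H$-label and the labels of $\fin(v)$ in the two disk instances. A vertex $u\notin V(H)$ stores the $H$-labels of its guards and its own labels in the two disk instances. One more bit records membership in $H$. By Claim~\ref{cl:guards} and Theorems~\ref{thm:source} and~\ref{thm:disk}, these labels are as required.
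\end{proof}

\subsection{Layers}

\begin{proof}[Proof of Theorem~\ref{thm:planar} assuming Theorem~\ref{thm:disk}]
Contract each strongly connected component; its vertices will share one label. Each label also stores the number of its connected component. We may thus assume that $G$ is acyclic and connected.

We use the layering of Thorup~\cite{Thorup}. Let $r$ be a source and let $L_1$ be the set of vertices that $r$ reaches. For $k\ge2$, let $L_k$ consist of the vertices outside $L_{<k}:=L_1\cup\dots\cup L_{k-1}$ that reach $L_{<k}$ if $k$ is even, and that are reached from $L_{<k}$ if $k$ is odd. The layers partition $V(G)$, and each $G[L_{<k}]$ is connected. No edge leaves $L_{<k+1}$ when $k$ is odd, and no edge enters it when $k$ is even. It follows that an edge between different layers goes from an even layer to an adjacent odd layer. In particular, a dipath changes layer at most once.

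Let $G_1:=G[L_1\cup L_2]$, with $s:=r$. For $k\ge2$, obtain $G_k$ from $G[L_{<k+2}]$ by contracting $L_{<k}$ to a vertex $s$ and, if $k$ is even, reversing all edges. Each $G_k$ is planar and acyclic, $s$ is a source, and the vertices that $s$ reaches are those of $L_k\cup\{s\}$. Up to the reversal, reachability within $L_k\cup L_{k+1}$ is the same in $G_k$ as in $G$.

A vertex of $L_k$ stores $k$ and its labels from Lemma~\ref{lem:twolayers} in $G_k$ and, if $k\ge2$, in $G_{k-1}$. Let $u\in L_i$ and $v\in L_j$. For $u\reach v$ to hold, we need $i=j$, or $i$ even and $|i-j|=1$. In these cases let $k:=\min\{i,j\}$. If $k$ is odd, then $v\in L_k$ and we test whether $u\reach v$ in $G_k$. If $k$ is even, then $u\in L_k$ and we test whether $v\reach u$ in $G_k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:genus}]
Define the digraphs $G_k$ as above. They have Euler genus at most $g$, and it suffices to label each of them. Every vertex of $L_{k+1}$ reaches $L_k$ in $G_k$. So $G_k$ has a spanning tree rooted at $s$ in which each root path is a union of at most two dipaths. By Lemma~\ref{lem:cut}, deleting at most $4g$ dipaths from $G_k$ leaves a planar digraph, which we label by Theorem~\ref{thm:planar}.

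For each deleted dipath $Q$, every vertex also stores the position of the first vertex of $Q$ that it reaches and of the last vertex of $Q$ that reaches it, if these exist. Comparing these positions detects every dipath that meets $Q$. The planar labels detect all remaining dipaths.
\end{proof}

\section{Labels in a disk}\label{sec:disk}

We now prove Theorem~\ref{thm:disk}. Fix a disk instance $(D,\rho)$. Inner vertices that reach no terminal cover nothing. We give them a special label and delete them.

\subsection{Bags}

An \emph{arc} is a set of cyclically consecutive terminals, possibly empty or equal to $[N]$. The complement of an arc is an arc. A \emph{gap} of $S\subseteq[N]$ is a maximal arc disjoint from $S$.

\begin{lemma}\label{lem:bags}
There are a tree $\T$ and sets $S_f\subseteq[N]$, for $f\in V(\T)$, such that
\begin{itemize}
\item[(B1)] for each terminal $p$, the nodes $f$ with $p\in S_f$ form a non-empty subtree;
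\item[(B2)] each set $A(u)$, and each pair of cyclically consecutive terminals, is contained in some $S_f$;
\item[(B3)] if each of $A$ and $A'$ is of the form $A(u)$ or $S_f$, then $A\setminus A'$ is contained in one gap of $A'$.
\end{itemize}
\end{lemma}

\begin{proof}
To the underlying graph of $D$ add the cycle $1,\dots,N$ along the boundary, and a vertex $t$ outside the disk adjacent to all terminals. Add further edges inside the disk to get a plane triangulation $\Delta$. Reachability still refers to $D$.

Define a spanning tree of $\Delta$ rooted at $t$. The parent of a terminal is $t$, and the parent of an inner vertex is its successor on a shortest dipath to the set of terminals. Let $(B_f)_{f\in V(\T)}$ be the tree-decomposition from Lemma~\ref{lem:cotree}, and let $S_f$ be the set of terminals reached by some vertex of $B_f\setminus\{t\}$. The vertices that reach a terminal $p$ induce a connected subgraph of $\Delta$, which gives (B1). Every vertex and every edge of $\Delta$ lies in some $B_f$, which gives (B2).

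Each vertex of $B_f\setminus\{t\}$ is reached by a corner of $f$ other than $t$. So in (B3) there are cliques $Z,Z'$ of $\Delta-t$ such that $A$ and $A'$ are the sets of terminals reached from $Z$ and from $Z'$. If (B3) fails, there are distinct terminals $a,b,c,d$ in this cyclic order with $a,c\in A'$ and $b,d\in A\setminus A'$.

Take dipaths from $Z$ to $b$ and to $d$. Together with at most one edge of the clique $Z$, they form a connected subgraph of $\Delta-t$ in which every vertex reaches $b$ or $d$. Likewise, $a$ and $c$ lie in a connected subgraph of $\Delta-t$ in which every vertex is reached from $Z'$. Both subgraphs are drawn in the disk, so they share a vertex. Then $b\in A'$ or $d\in A'$, a contradiction.
\end{proof}

From now on, \emph{bag} means one of the sets $S_f$. We attach to $\T$ a new leaf with an empty bag, which preserves (B1)--(B3). Taking the complement of the gap in (B3) shows that, for all $A,A'$ as in (B3),
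\begin{equation}\label{eq:arc}
A\cap A'=A\cap I\quad\text{for some arc }I.
\end{equation}

Let $\Gamma$ be the graph on $[N]$ in which two terminals are adjacent if some bag contains both. The bags form a tree-decomposition of $\Gamma$. By (B2), $\Gamma$ contains the cycle $1,\dots,N$, and each $A(u)$ is a clique of $\Gamma$. We identify components of subgraphs of $\Gamma$ with their vertex sets.

\subsection{The hierarchy}

\begin{lemma}\label{lem:pieces}
There is a hierarchy on $[N]$, with bags $U^1_X,U^2_X,S^1_X,S^2_X$ for each piece $X$, such that the following hold with $C_X:=X\cap(S^1_X\cup S^2_X)$:
\begin{itemize}
\item[(H1)] $X$ is a component of $\Gamma-(U^1_X\cup U^2_X)$;
\item[(H2)] the children of $X$ are the components of $\Gamma[X\setminus C_X]$;
\item[(H3)] $X$ is a union of at most two arcs.
\end{itemize}
\end{lemma}

\begin{proof}
We build the hierarchy from the root, for which $U^1_X$ and $U^2_X$ are the empty bag. Suppose that $X$ satisfies (H1) with $U^1_X=S_{f_1}$ and $U^2_X=S_{f_2}$. Let $S_{f_3}$ be the bag given by Lemma~\ref{lem:balanced} for $X$. Let $f_4$ be the median of $f_1,f_2,f_3$ in $\T$, that is, the node common to the three paths between them. Set $S^1_X:=S_{f_3}$ and $S^2_X:=S_{f_4}$, and define the children by (H2). Each has size at most $|X|/2$.

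A child $Y$ is connected and disjoint from these four bags. So the nodes whose bags meet $Y$ lie in one component $\T'$ of $\T-\{f_1,\dots,f_4\}$. At most two of the four nodes are adjacent to $\T'$. Otherwise the median of three distinct ones would lie in $\T'$, whereas it equals $f_4$. A neighbour of $Y$ outside $Y$ lies in a bag of $\T'$ and in one of the four bags. By (B1), it lies in the bag of a node $f_i$ adjacent to $\T'$. These at most two bags give (H1) for $Y$.

It remains to deduce (H3) from (H1). By (B3), two adjacent vertices of $\Gamma-U^i_X$ lie in the same gap of $U^i_X$. Hence $X$ is contained in the intersection of a gap of $U^1_X$ and a gap of $U^2_X$. This intersection is a union of at most two arcs. Each of them is connected in $\Gamma-(U^1_X\cup U^2_X)$, and so is contained in $X$ or disjoint from $X$.
\end{proof}

Every terminal lies in exactly one set $C_X$, namely that of the deepest piece containing it. For a terminal $z$, let $P(z)$ be the branch of pieces that contain $z$. For an inner vertex $u$, let $P(u)$ consist of the pieces that meet $A(u)$. This is also a branch, since by (H2) a clique meets at most one child of each piece.

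The next lemma says that a piece $Y\in P(u)$ almost determines $A(u)\setminus Y$.

\begin{lemma}\label{lem:traces}
For each pair $X\prec Y$ there is a family $\F(X,Y)$ of at most $2^8$ subsets of $C_X$ with the following property. For every inner vertex $u$ and every $Y\in P(u)$, we have $A(u)\cap C_X\in\F(X,Y)$ for all but at most four pieces $X\prec Y$.
\end{lemma}

\begin{proof}
Fix $Y$, and let $U\in\{U^1_Y,U^2_Y\}$. For $X\prec Y$, \eqref{eq:arc} gives arcs $I_1,I_2$ with $U\cap S^j_X=U\cap I_j$. Thus
\[
U\cap C_X=U\cap X\cap(I_1\cup I_2).
\]
By (H3), $X\cap(I_1\cup I_2)$ is a disjoint union of at most four arcs. Call their intersections with $U$ the \emph{$U$-blocks} of $X$. Each $U$-block is consecutive in the cyclic order of $U$, and the $U$-blocks of all the pieces $X\prec Y$ are pairwise disjoint. Over both choices of $U$, a piece $X$ has at most eight blocks. Let $\F(X,Y)$ consist of all unions of these blocks.

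Suppose that $Y\in P(u)$. By \eqref{eq:arc}, $U\cap A(u)$ is consecutive in the cyclic order of $U$. Call a block \emph{split} if it has elements both in and outside $A(u)$. A split $U$-block contains two cyclically consecutive elements of $U$ of which exactly one is in $A(u)$. There are at most two such pairs. So at most two $U$-blocks are split, and at most four pieces $X\prec Y$ have a split block.

Finally, $A(u)$ is a clique that meets $Y$, so $A(u)\setminus Y\subseteq U^1_Y\cup U^2_Y$ by (H1). Since $C_X\cap Y=\emptyset$, the blocks of $X$ cover $A(u)\cap C_X$. If none of them is split, then $A(u)\cap C_X\in\F(X,Y)$.
\end{proof}

We discard from $\F(X,Y)$ any set that is not of the form $A(u)\cap C_X$.

\subsection{Definition of the keys}

The \emph{home} of a terminal $p$ is the deepest piece that contains $J(p)$. Let $W^0_X$ be the set of terminals with home $X$, and let $W^j_X:=W^0_X\cap S^j_X$ for $j\in\{1,2\}$. Thus $W^1_X\cup W^2_X=W^0_X\cap C_X$.

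An element $p$ of a set $A\subseteq[N]$ is \emph{outermost in $A$} if $p\notin J(q)$ for all $q\in A\setminus\{p\}$. The intervals of the outermost elements are pairwise disjoint. A terminal $p$ \emph{escapes} a piece $X$ if $p\in X$ and $J(p)\not\subseteq X$. Let $E_X(A)$ be the set of outermost elements of $A$ that escape $X$. By (H3), $X$ consists of at most three maximal intervals of $[N]$. If $p$ escapes $X$, then $J(p)$ contains the last element of one of them. Therefore
\begin{equation}\label{eq:escape}
|E_X(A)|\le3 .
\end{equation}

For a terminal $z$, a piece $X\in P(z)$ and $j\in\{0,1,2\}$, let
\[
c^j_X(z):=\max\{p\in W^j_X: z\in J(p)\},
\]
which is left undefined if the set is empty.

For an inner vertex $u$ and a piece $X\in P(u)$, the \emph{tests} of $u$ at $X$ are the following triples. The first entry is the \emph{type} of the test.
\begin{itemize}
\item $(0,p,\rho(p))$, for each $p\in W^0_X\setminus C_X$ that is outermost in $A(u)$.
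\item $(j,\min B,\max_{p\in B}\rho(p))$, for each $j\in\{1,2\}$ and each \emph{run} $B$ of $A(u)$ in $W^j_X$. A run is a maximal non-empty subset of $A(u)\cap W^j_X$ that is consecutive in the linear order of $W^j_X$.
\end{itemize}
In a test of type $0$, the terminal $p$ lies in the child of $X$ on $P(u)$ and escapes that child. So there are at most three such tests, by \eqref{eq:escape}. For $j\in\{1,2\}$, apply \eqref{eq:arc} to $S^j_X\cap A(u)$. It shows that $W^j_X\cap A(u)$ is the intersection of $W^j_X$ with an arc, so there are at most two runs. Note also that the tests of types $1$ and $2$ depend only on $X$ and $A(u)\cap C_X$.

\begin{lemma}\label{lem:test}
An inner vertex $u$ covers a terminal $z$ if and only if, for some $X\in P(u)\cap P(z)$ and some test $(j,x,y)$ of $u$ at $X$, the terminal $c^j_X(z)$ is defined and $x\le c^j_X(z)\le y$.
\end{lemma}

\begin{proof}
Suppose that $c:=c^j_X(z)$ satisfies $x\le c\le y$. We first find $p\in A(u)$ with $c\in J(p)$. If $j=0$, take $p=x$. Otherwise the test comes from a run $B$. If $c\le\max B$, then $c\in B$ and we take $p=c$. If $c>\max B$, we take $p\in B$ with $\rho(p)=y$. In all cases $z\in J(c)\subseteq J(p)$ by \eqref{eq:nested}, so $u$ covers $z$.

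Conversely, let $p$ be the least element of $A(u)$ with $z\in J(p)$. By \eqref{eq:nested}, $p$ is outermost in $A(u)$. Its home $X$ contains $p$ and $z$, so $X\in P(u)\cap P(z)$. There is a test $(j,x,y)$ at $X$ with $p\in W^j_X$, $x\le p$ and $\rho(p)\le y$. It has type $0$ if $p\notin C_X$, and comes from a run containing $p$ otherwise. Then $c^j_X(z)$ is defined, and
\[
x\le p\le c^j_X(z)\le z\le\rho(p)\le y.\qedhere
\]
\end{proof}

We now define a key system whose objects are the vertices of $D$. For a terminal $z$, the set $K_X(z)$ contains those $c^j_X(z)$ that are defined. For an inner vertex $u$, the set $K_X(u)$ contains $x$ and $y$ for each test $(j,x,y)$ at $X$. In both cases, if the branch continues from $X$ to a child $X^+$, we add one more key, the \emph{link} $\min X^+$. Each set of keys has size at most $15$.

\subsection{Bounding the length of the labels}

\begin{lemma}\label{lem:predictable}
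This key system is $2^{12}$-predictable.
\end{lemma}

\begin{proof}
For a piece $Y$, let $\partial Y$ be the set of first and last elements of its maximal intervals, so that $|\partial Y|\le6$. For $X\prec Y$, let $K(X,Y)$ consist of
\begin{enumerate}
\item[(i)] $\min X^+$, where $X^+$ is the child of $X$ that contains $Y$;
\item[(ii)] the terminals $c^j_X(e)$, for $e\in\partial Y$ and $j\in\{0,1,2\}$;
\item[(iii)] the keys of the tests of types $1$ and $2$ determined by each set in $\F(X,Y)$;
\item[(iv)] $p$ and $\rho(p)$, whenever $X\prec Z\prec Y$, $F\in\F(Z,Y)$ and $p\in E_Z(F)$.
\end{enumerate}
Then $|K(X,Y)|\le1+18+8\cdot2^8+6\cdot2^8(\dist(X,Y)-1)$, which gives (K1). To check (K2), fix an object and a piece $Y$ on its branch. All its links at pieces $X\prec Y$ are supplied by (i).

\smallskip
\noindent\textbf{Case 1: the object is a terminal $z$.}
For a terminal $e$, let $\Lambda(e):=\{p:e\in J(p)\}$. As $p$ increases through $\Lambda(e)$, the intervals $J(p)$ decrease under inclusion, and so the homes move weakly down the branch $P(e)$. Hence the sets $\Lambda(e)\cap W^0_X$ divide $\Lambda(e)$ into consecutive segments. Also, $\Lambda(e)\cap\Lambda(z)$ is an initial segment of $\Lambda(e)$. It follows that for all but at most one $X$, the set $\Lambda(e)\cap W^0_X$ is contained in $\Lambda(z)$ or disjoint from it. Discard these exceptional pieces for all $e\in\partial Y$, at most six in total.

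Let $X\prec Y$ be a remaining piece. If $p\in\Lambda(z)\cap W^0_X$, then $J(p)$ contains $z\in Y$ but is not contained in $Y$. So $J(p)$ contains some $e\in\partial Y$. Thus $\Lambda(z)\cap W^0_X$ is the union of some of the sets $\Lambda(e)\cap W^0_X$ with $e\in\partial Y$. Each $c^j_X(z)$ that is defined therefore equals $c^j_X(e)$ for some $e\in\partial Y$, and is supplied by (ii).

\smallskip
\noindent\textbf{Case 2: the object is an inner vertex $u$.}
Call a piece $Z\prec Y$ \emph{irregular} if $A(u)\cap C_Z\notin\F(Z,Y)$. By Lemma~\ref{lem:traces}, at most four pieces are irregular. Let
\[
E:=E_Y(A(u))\cup\bigcup_{Z\text{ irregular}}E_Z(A(u)).
\]
By \eqref{eq:escape}, $|E|\le15$. Discard the irregular pieces and the homes of the elements of $E$, at most $19$ pieces in total.

Let $X\prec Y$ be a remaining piece. The keys of the tests of types $1$ and $2$ at $X$ are supplied by (iii). Consider a test $(0,p,\rho(p))$ at $X$. The terminal $p$ is outermost in $A(u)$ and has home $X$. So $p\notin E$, and $p$ escapes every piece below $X$ that contains it. In particular $p\notin Y$.

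Let $Z$ be the piece with $p\in C_Z$. It lies on $P(u)$. We have $X\prec Z$ because $p\in X\setminus C_X$, and $Z\prec Y$ because $p\notin Y$. Since $p\in E_Z(A(u))\setminus E$, the piece $Z$ is not irregular. Hence $F:=A(u)\cap C_Z$ belongs to $\F(Z,Y)$. As $p$ is also outermost in $F$, we get $p\in E_Z(F)$, and both keys of the test are supplied by (iv).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disk}]
By Lemma~\ref{lem:predictable}, we can apply Lemma~\ref{lem:trees} to obtain the search trees $T_X$. The label of a vertex $o$ of $D$ has one record for each piece $X\in P(o)$, starting from the root. The record lists the link, if there is one, and then either the tests of $o$ at $X$ or the three values $c^j_X(o)$, with undefined values marked as such. Every key is written as its signature in $T_X$. There are at most $\log N+1$ records, each with a bounded number of fields, and the signatures have total length $O(\log N)$. So the label has $O(\log N)$ bits.

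The decoder reads the labels of $u$ and $z$ in parallel. Their first records both belong to the root. If the current records belong to the same piece, then the next ones do so exactly when both links exist and have the same signature. The decoder thus finds the records of all pieces $X\in P(u)\cap P(z)$. Two such records use the same tree $T_X$, so their keys can be compared. The decoder accepts if and only if the condition of Lemma~\ref{lem:test} holds.
\end{proof}

\section{Conclusion}

Our decoder may compare $\Theta(\log n)$ pairs of keys, whereas a bound on Boolean dimension requires a constant number of comparisons. The reduction in Lemma~\ref{lem:twolayers} uses only a constant number of queries, so disk instances seem a good place to study the question of Ne\v{s}et\v{r}il and Pudl\'ak.

It would also be interesting to know whether $O(\log n)$ bits suffice for the digraphs of every proper minor-closed class. Our proof does not handle vortices, because dipaths can cross in a vortex without meeting, and (B3) can then fail.

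\begin{thebibliography}{99}

\bibitem{AGKR}
S.~Alstrup, C.~Gavoille, H.~Kaplan, and T.~Rauhe.
Nearest common ancestors: a survey and a new algorithm for a distributed environment.
\emph{Theory of Computing Systems}, 37(3):441--456, 2004.

\bibitem{BMT}
H.~S. Blake, P.~Micek, and W.~T. Trotter.
Boolean dimension and dim-boundedness: planar cover graph with a zero.
arXiv:2206.06942, 2022.

\bibitem{BEGS}
M.~Bonamy, L.~Esperet, C.~Groenland, and A.~Scott.
Optimal labelling schemes for adjacency, comparability, and reachability.
In \emph{STOC 2021}, pages 1109--1117.

\bibitem{CG}
B.~Chazelle and L.~J. Guibas.
Fractional cascading: I. A data structuring technique.
\emph{Algorithmica}, 1:133--162, 1986.

\bibitem{DEGJMM}
V.~Dujmovi\'c, L.~Esperet, C.~Gavoille, G.~Joret, P.~Micek, and P.~Morin.
Adjacency labelling for planar graphs (and beyond).
\emph{Journal of the ACM}, 68(6):Article 42, 2021.

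\bibitem{DGJMMW}
V.~Dujmovi\'c, C.~Gavoille, G.~Joret, P.~Micek, P.~Morin, and D.~R. Wood.
Adjacency labelling for proper minor-closed graph classes.
arXiv:2605.06616, 2026.

\bibitem{Eppstein99}
D.~Eppstein.
Subgraph isomorphism in planar graphs and related problems.
\emph{Journal of Graph Algorithms and Applications}, 3(3):1--27, 1999.

\bibitem{Eppstein03}
D.~Eppstein.
Dynamic generators of topologically embedded graphs.
In \emph{SODA 2003}, pages 599--608.

\bibitem{EJM}
L.~Esperet, G.~Joret, and P.~Morin.
Sparse universal graphs for planarity.
\emph{Journal of the London Mathematical Society}, 2023. arXiv:2010.05779.

\bibitem{HRT}
J.~Holm, E.~Rotenberg, and M.~Thorup.
Planar reachability in linear space and constant time.
In \emph{FOCS 2015}, pages 370--389.

\bibitem{Kameda}
T.~Kameda.
On the vector representation of the reachability in planar directed graphs.
\emph{Information Processing Letters}, 3(3):75--77, 1975.

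\bibitem{KNR}
S.~Kannan, M.~Naor, and S.~Rudich.
Implicit representation of graphs.
\emph{SIAM Journal on Discrete Mathematics}, 5(4):596--603, 1992.

\bibitem{NP}
J.~Ne\v{s}et\v{r}il and P.~Pudl\'ak.
A note on Boolean dimension of posets.
In \emph{Irregularities of Partitions}, pages 137--140. Springer, 1989.

\bibitem{RS}
N.~Robertson and P.~D. Seymour.
Graph minors. II. Algorithmic aspects of tree-width.
\emph{Journal of Algorithms}, 7(3):309--322, 1986.

\bibitem{Subramanian}
S.~Subramanian.
A fully dynamic data structure for reachability in planar digraphs.
In \emph{ESA 1993}, pages 372--383.

\bibitem{Thorup}
M.~Thorup.
Compact oracles for reachability and approximate distances in planar digraphs.
\emph{Journal of the ACM}, 51(6):993--1024, 2004. Preliminary version in \emph{FOCS 2001}.

\end{thebibliography}

\end{document}
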